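\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}
\title{Flow lines, deficient values\\ and two problems of Edrei and Fuchs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Edrei and Fuchs asked whether an entire function of finite order, whose deficiencies have sum close to $2$, can have infinitely many deficient values. It will be proved that it cannot: the number of finite deficient values is at most the integer nearest to the lower order. The proof applies a length-area method for complex flows to show that, if a uniform flow is disturbed by sources of small total strength, then its potential changes sign only once on most horizontal lines. In contrast, an example will show that the regions where such a flow is at rest can meet every vertical line in a fixed strip. This disproves the conjecture of Fuchs that $\delta(0,f'/f)=0$ for entire functions $f$ of order less than $1/2$.
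\end{abstract}

\section{Introduction}

If $F$ is analytic and locally univalent then the flows
\begin{equation}
\label{flows}
\dot z = \frac1{F'(z)}, \qquad \dot z = \overline{F'(z)}
\end{equation}
have the same trajectories, namely the curves on which $\im F$ is constant and $\re F$ increases. A family of trajectories may therefore be measured by the set of values which $\im F$ takes on it. Langley \cite[Theorem 1.2]{La} combined this with the argument behind the Gross star theorem \cite[p.292]{Nev} to obtain the following.

\begin{thm}[\cite{La}]
\label{thmLa}
Suppose that $f$ is transcendental entire, that $f(z_0) \neq 0$, and that $F$ is the primitive of $1/f$ near $z_0$ with $F(z_0)=0$. For almost every small real $y$, the trajectory of $\dot z = f(z)$ through $F^{-1}(iy)$ does not reach infinity in finite increasing time.
\end{thm}

Two ideas drive the proof. First, if every trajectory in a family has to cross a given system of curves, then the measure of the family is at most the length of the image of those curves under $F$. Second, when the curves are concentric circles, the Cauchy-Schwarz inequality converts these lengths into an area. The aim here is to apply both ideas to a problem on deficient values. The notation of Nevanlinna theory is as in \cite{Hay}.

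For a transcendental entire function $f$ we have $\delta(\infty,f)=1$ and
$$
\Delta(f) = \sum_{a \in \C} \delta(a,f) \leq 1 .
$$
Pfluger \cite{Pf} proved that if $f$ has finite order and $\Delta(f)=1$ then the order is a positive integer $p$, and $f$ has at most $p$ finite deficient values. On the other hand, Arakelyan \cite{Ar} constructed entire functions of every order greater than $1/2$ with infinitely many deficient values. Edrei and Fuchs \cite{EF1,EF2} showed that much of Pfluger's theorem survives when $\Delta(f)$ is only close to $1$: the order is then close to an integer $p$, and at most $p$ values account for nearly all of $\Delta(f)$. This leaves room for further values with very small deficiencies, and it is an old problem of Edrei and Fuchs whether there can be infinitely many of these (see \cite[Problem 2]{Er}). It turns out that the bound of Pfluger persists unchanged.

\begin{thm}
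\label{thmEF}
To each $\Lambda > 0$ corresponds $\varepsilon > 0$ with the following property. Let $f$ be a transcendental entire function of lower order $\lambda \leq \Lambda$, with $\Delta(f) > 1 - \varepsilon$. Then $|\lambda - p| < 1/2$ for some positive integer $p$, and $f$ has at most $p$ finite deficient values.
\end{thm}

The bound $p$ is attained by $\int_0^z \exp(t^p) \, dt$. Some restriction on growth is needed, since an entire function of infinite order can have $\Delta(f)=1$ and infinitely many deficient values \cite[Chapter 4]{Hay}. The proof uses compactness and gives no explicit value for $\varepsilon$.

Eremenko \cite[Problem 2]{Er} identified the underlying question in potential theory. Let $u_k$ be subharmonic on the square $|x|<1$, $|y|<1$, and tend uniformly to $x$, where $z = x+iy$. Can the components of $\{ u_k < 0 \}$, other than that containing $-1/2$, together meet every horizontal segment crossing the square? A negative answer will follow from the next result, in which
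$$
U^\mu(z) = \int \log |z - \zeta| \, d \mu(\zeta)
$$
and $\| \mu \|$ is the total mass of $\mu$. Its gradient flow is a uniform flow disturbed by the sources $\mu$, and away from the sources has the second form in (\ref{flows}).

\begin{thm}
\label{thmlines}
Let $\mu$ be a finite positive measure with compact support in $\C$, let $c \in \R$, and set $u(z) = x + c + U^\mu(z)$. For every real $y$ outside a set of measure at most $640 \| \mu \|$, there exists $z_0$ with $\im z_0 = y$ such that
\begin{equation}
\label{onecross}
u(z_0 - t) \leq - \frac{t}2 \quad \hbox{and} \quad u(z_0+t) \geq \frac{t}4 \quad \hbox{for all $t > 0$.}
\end{equation}
\end{thm}

Theorem \ref{thmlines} concerns a single level of $u$. One might hope similarly that the regions on which $u$ is constant, taken over all levels, must miss most vertical lines. This is connected with the conjecture of Fuchs that $\delta(0,f'/f) = 0$ for every transcendental entire function $f$ of order $\rho < 1/2$ (see \cite[Problem 1]{Er}). For such $f$ it is known that $f'/f$ has infinitely many zeros \cite{CER}, and Eremenko, Langley and Rossi \cite{ELR} proved that
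\begin{equation}
\label{elr}
\delta(0, f'/f) \leq 1 - \cos \pi \rho .
\end{equation}
Thus the conjecture holds for $\rho=0$. It fails for every other order.

\begin{thm}
\label{thmF}
For each $\rho \in (0, 1/2)$ there exists an entire function $f$ of order $\rho$ such that $\delta(0, f'/f) > 0$.
\end{thm}

The deficiency obtained is small, and no claim is made about the sharpness of (\ref{elr}). Both problems are recorded as open in \cite{Er}, and the author knows of no earlier solution to either.

Theorem \ref{thmlines} is proved in \S\ref{pflines}, and Theorem \ref{thmEF} is deduced from it in \S\ref{pfEF}. The example in \S\ref{example} answers the subharmonic form of Fuchs' question posed in \cite{Er}, and leads to the proof of Theorem \ref{thmF} in \S\ref{pfF}.

\section{Proof of Theorem \ref{thmlines}}\label{pflines}

Write $B(z,s)$ for the open disc of centre $z$ and radius $s$. The following form of Cartan's lemma results from applying the Vitali covering lemma to the discs with $\nu(B(z,s)) > \tau s$.

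\begin{lem}
\label{cartan}
Let $\nu$ be a finite positive measure on $\C$ and let $\tau > 0$. Then $\nu(B(z,s)) \leq \tau s$ for all $s > 0$, provided that $z$ lies outside a countable union of open discs whose radii have sum at most $5 \| \nu \| / \tau$.
\end{lem}

Put $m = \| \mu \|$. It suffices to prove the theorem when $\mu$ has a smooth density and $0$ is a regular value of $u$. Indeed, radial mollification gives smooth functions $u_j$ of the same form and the same mass $m$, which decrease to $u$ and agree with $u$ outside a fixed disc. By Sard's theorem there are constants $c_j \to 0$ such that $0$ is a regular value of $u_j + c_j$. Let $Y_j$ be the exceptional set for $u_j+c_j$. Then $Y = \liminf Y_j$ has measure at most $640 m$. If $y \notin Y$ then infinitely many $j$ supply a point $z_0$. These points are bounded, being zeros of $u_j + c_j$ on a fixed horizontal line, and any limit point of them satisfies (\ref{onecross}).

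Assume henceforth that $u$ is smooth and that $0$ is a regular value. As $z \to \infty$,
$$
u(z) = x + m \log |z| + O(1), \qquad u_x - i u_y = 1 + \frac{m}{z} + O(|z|^{-2}) .
$$
When $|y|$ is large the horizontal line at height $y$ therefore contains exactly one zero of $u$, at which $x = O(\log |y|)$, and the remaining zeros of $u$ form a bounded set. So the zero set consists of one smooth curve $\Gamma$, tending to infinity in both directions, and finitely many closed curves. Let $\Omega_-$ and $\Omega_+$ be the components of $\C \setminus \Gamma$ to the left and right of $\Gamma$ respectively. Map $\Omega_\pm$ conformally onto the half-plane $H_\pm = \{ w : \pm \re w > 0 \}$ by a function $\psi_\pm$ fixing $\infty$. Since $\Gamma$ is smooth, $\psi_\pm'$ extends continuously and without zeros to $\Gamma$ \cite[Chapter 3]{Pom}.

For large $z$ with $|\arg (\pm z)| < 3 \pi /4$ we have $u = \re \Phi_\pm$, where $\Phi_\pm$ is analytic, $\Phi_\pm(z) = z + O(\log |z|)$ and $\Phi_\pm' = u_x - iu_y$. Hence $\Phi_\pm$ maps a neighbourhood of $\infty$ in $\Omega_\pm$ conformally onto a neighbourhood of $\infty$ in $H_\pm$. By reflection, $\psi_\pm \circ \Phi_\pm^{-1}(w) = aw + ib + O(1/w)$ near $\infty$, with $a > 0$ and $b$ real, and we normalise $\psi_\pm$ so that $a = 1$. This gives, as $z \to \infty$ in $\Omega_\pm$,
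\begin{equation}
\label{asymp}
\psi_\pm(z) \sim z, \qquad \re \psi_\pm(z) - u(z) \to 0, \qquad \psi_\pm'(z) = 1 + \frac{m}z + O(|z|^{-2}) .
\end{equation}
The subharmonic function $u - \re \psi_\pm$ vanishes on $\Gamma$, and so the maximum principle yields
\begin{equation}
\label{major}
u \leq \re \psi_\pm \quad \hbox{on $\Omega_\pm$.}
\end{equation}

\begin{lem}
\label{lemcontract}
The inequality $|\psi_-'| \leq 1$ holds throughout $\Omega_-$.
\end{lem}
\textit{Proof.} Fix $z_1 \in \Gamma$, and let $n$ be the unit normal at $z_1$ pointing into $\Omega_+$. By (\ref{major}),
\begin{equation}
\label{normal}
|\psi_-'(z_1)| \leq \frac{\partial u}{\partial n}(z_1) \leq |\psi_+'(z_1)| .
\end{equation}
The function $F_\pm = \log ( \psi_\pm - \psi_\pm(z_1))$ maps $\Omega_\pm$ onto a horizontal strip of width $\pi$. Each trajectory of $\dot z = 1/F_\pm'(z)$ runs from $z_1$ to $\infty$, and so crosses every circle $|z - z_1| = t$. Let $\Sigma_\pm(t)$ be the part of this circle in $\Omega_\pm$, and $\theta_\pm(t)$ its angular measure. Then $F_\pm(\Sigma_\pm(t))$ has length at least $\pi$, and the Cauchy-Schwarz inequality gives
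$$
\pi^2 \leq \left( \int_{\Sigma_\pm(t)} |F_\pm'| \, |dz| \right)^2 \leq t \, \theta_\pm(t) \int_{\Sigma_\pm(t)} |F_\pm'|^2 \, |dz| .
$$
Let $r \to 0$ and $R \to \infty$. On the part of $\Omega_\pm$ where $r < |z - z_1| < R$ we have, by (\ref{asymp}),
$$
\log r + \log |\psi_\pm'(z_1)| - o(1) \leq \re F_\pm \leq \log R + o(1) .
$$
Estimating the area of the image of this set under $F_\pm$, we obtain
$$
\pi^2 \int_r^R \frac{dt}{t \, \theta_\pm(t)} \leq \pi \left( \log \frac{R}{r} - \log |\psi_\pm'(z_1)| + o(1) \right) .
$$
Now $\theta_+ + \theta_- \leq 2 \pi$, so that $1/\theta_+ + 1/\theta_- \geq 2/\pi$. Adding the two inequalities therefore gives
\begin{equation}
\label{product}
|\psi_+'(z_1) \psi_-'(z_1)| \leq 1 .
\end{equation}
It follows from (\ref{normal}) and (\ref{product}) that $|\psi_-'| \leq 1$ on $\Gamma$. Since $\psi_-' \to 1$ at infinity, the maximum principle completes the proof.
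\hfill$\Box$
\vspace{.1in}

Product inequalities such as (\ref{product}) go back to Beurling; compare \cite{ACF,BCGJ}. The point here is that the positivity of $\mu$ gives (\ref{normal}), which turns a bound for the product into a bound for one factor.

\begin{lem}
\label{lemleft}
For $y$ outside a set $Y'$ of measure at most $40 \pi^2 m$, the leftmost point $z_0$ of $\Gamma$ with $\im z_0 = y$ satisfies $u(z_0 - t) \leq -t/2$ for all $t > 0$.
\end{lem}
\textit{Proof.} Let $\phi$ be the inverse of $\psi_-$, and set $h(w) = 1 - \re \psi_-'(\phi(w))$. Then $h$ is harmonic on $H_-$, continuous on its closure, and tends to $0$ at infinity, while $h \geq 0$ by Lemma \ref{lemcontract}. Thus
$$
h(w) = \frac1\pi \int \frac{ |\re w| }{|w - \xi|^2} \, d\nu(\xi) \qquad (w \in H_-),
$$
where $\nu$ is the positive measure $h(\xi) |d\xi|$ on the imaginary axis. By (\ref{asymp}) we have $s h(-s) \to m$ as $s \to + \infty$, so that $\| \nu \| = \pi m$.

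Suppose that $\nu(B(w,r)) \leq r/2$ for all $r > 0$. If $s = - \re w > 0$ then
$$
h(w) = \frac{2s}{\pi} \int_s^\infty \frac{\nu(B(w,r))}{r^3} \, dr \leq \frac1\pi ,
$$
and if $\re w = 0$ then $h(w) \leq 1/4$ by continuity. Hence, by Lemma \ref{cartan}, the compact set $\{ h \geq 1/2 \}$ lies in a finite union $V$ of open discs whose radii have sum at most $10 \pi m$. The set $\Sigma = \partial V \cap \overline{H_-}$ has length at most $20 \pi^2 m$. On $\Sigma$ we have $h < 1/2$, and so $|\phi'| < 2$. Therefore $Y' = \im \phi(\Sigma)$ has measure at most $40 \pi^2 m$.

Let $y \notin Y'$. The image under $\psi_-$ of the half-line $\{ z_0 - t : t > 0 \}$ is a trajectory of $\dot w = 1/\phi'(w)$ on which $\im \phi = y$. It comes from infinity and cannot cross $\Sigma$, so it never enters $V$. Thus $\re \psi_-' > 1/2$ on the half-line. Since $\re \psi_-(z_0) = 0$, integration and (\ref{major}) give $u(z_0 - t) \leq \re \psi_-(z_0-t) \leq - t/2$.
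\hfill$\Box$
\vspace{.1in}

It remains to pass from the left of $z_0$ to the right. Apply Lemma \ref{cartan} to $\mu$ with $\tau = 1/24$. Outside a set $Y''$ of values of $y$, of measure at most $240 m$, every point $z$ with $\im z = y$ satisfies $\mu(B(z,s)) \leq \tau s$ for all $s>0$. Let $y \notin Y' \cup Y''$, take $z_0$ from Lemma \ref{lemleft}, and let $t > 0$. Since $u(z_0) = 0$,
\begin{equation}
\label{second}
u(z_0+t) + u(z_0-t) = \int \log \left| 1 - \frac{t^2}{(\zeta - z_0)^2} \right| \, d\mu(\zeta) .
\end{equation}
For $|\zeta - z_0| \geq 2t$ the integrand is at least $-2t^2 |\zeta - z_0|^{-2}$, and this region contributes at least
$$
- 2t^2 \int_{2t}^\infty \frac{2 \mu(B(z_0,s))}{s^3} \, ds \geq - 2 \tau t .
$$
For $|\zeta - z_0| < 2t$ the integrand is at least
$$
- \log^+ \frac{2t}{|\zeta - z_0 - t|} - \log^+ \frac{2t}{|\zeta - z_0 + t|} ,
$$
and each of these two terms contributes at least
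$$
- \int_0^{2t} \frac{\mu(B(z_0 \pm t, s))}{s} \, ds \geq - 2 \tau t .
$$
So (\ref{second}) is at least $-6 \tau t = -t/4$, whence $u(z_0+t) \geq t/4$. Because $40 \pi^2 + 240 < 640$, Theorem \ref{thmlines} is proved.
\hfill$\Box$

\section{Proof of Theorem \ref{thmEF}}\label{pfEF}

The first step is to localise Theorem \ref{thmlines}.

\begin{lem}
\label{lemlocal}
There is an absolute constant $C$ with the following property. Let $u$ be subharmonic on $B(0,5)$, and let $u - x$ have $L^1$ norm at most $\eta$ there. Then for all $y \in (-1,1)$ outside a set of measure at most $C \eta$, the set $\{ x \in [-1,1] : u(x+iy) < 0 \}$ is either empty or an interval containing $-1$.
\end{lem}
\textit{Proof.} Let $\mu_1$ be the restriction to $B(0,4)$ of the Riesz measure of $u$. Integrating $u - x$ against the Laplacian of a fixed test function shows that $\| \mu_1 \| = O(\eta)$. The function $u - x - U^{\mu_1}$ is harmonic on $B(0,4)$ with $L^1$ norm $O(\eta)$. It therefore equals $a_0 + \re \sum_{n \geq 1} a_n z^n$, where $a_n = O(\eta 3^{-n})$. Define $\mu_2$ on the circle $\zeta = 2e^{i\theta}$ by
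$$
d\mu_2 = \left( A - \frac1\pi \, \re \sum_{n \geq 1} n a_n 2^n e^{in\theta} \right) d\theta ,
$$
with $A = O(\eta)$ chosen to make $\mu_2$ positive. Expanding the logarithm shows that $U^{\mu_2}$ differs from $\re \sum_{n \geq 1} a_n z^n$ by a constant on $B(0,2)$. Thus $u = x + c + U^{\mu_1 + \mu_2}$ on $B(0,2)$, and Theorem \ref{thmlines} applies.
\hfill$\Box$
\vspace{.1in}

Applied to $5u_k(z/5)$, this lemma answers the question of Eremenko stated in the introduction: for large $k$, most of the horizontal segments with $|y| < 1/5$ meet $\{ u_k < 0 \}$ in a single interval, which lies in the component containing $-1/2$.

\begin{lem}
\label{lemcircles}
Let $u_j$ be subharmonic on $\C$ and tend to $H(z) = \re (cz^p)$ in $L^1_{\rm loc}$, where $c \neq 0$ and $p$ is a positive integer. For each large $j$ there is a set of $t \in (1,2)$, of positive measure, for which $\{ z : |z| = t, \, u_j(z) < 0 \}$ consists of exactly $p$ arcs.
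\end{lem}
\textit{Proof.} After a rotation we may take $c > 0$. Let $s_0 = \frac12 \log 2$, let $\ell$ be small and positive, and let $\theta_1, \ldots, \theta_{2p}$ be the zeros of $\cos p \theta$ modulo $2\pi$. For each $\theta_l$ the function
$$
(cp \ell e^{ps_0})^{-1} \, u_j \left( \exp ( s_0 + \ell y + i (\theta_l \pm \ell x)) \right)
$$
is subharmonic in $x+iy$. With the appropriate choice of sign, it tends in $L^1(B(0,5))$ to
$$
e^{p \ell y} \, \frac{\sin p \ell x}{p \ell} = x + O(\ell) .
$$
Fix $\ell$ so small that, for large $j$, the $2p$ exceptional subsets of $(-1,1)$ arising from Lemma \ref{lemlocal} have total measure less than $1$. For any other $y \in (-1,1)$, put $t = \exp(s_0 + \ell y)$. On each of the arcs $|\theta - \theta_l| \leq \ell$ of the circle $|z| = t$, the set where $u_j < 0$ is then empty, or is a subarc containing the endpoint at which $H < 0$.

On the rest of the circle $|H| \geq c \sin p \ell$. Let $\mu_j$ be the Riesz measure of $u_j$ restricted to $B(0,4)$. Then $m_j = \| \mu_j \| \to 0$, and the harmonic functions $u_j - H - U^{\mu_j}$ tend to $0$ uniformly on $B(0,3)$. On that disc $U^{\mu_j} \leq m_j \log 7$. Moreover, Lemma \ref{cartan} with $\tau = 1$ gives
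$$
U^{\mu_j}(z) \geq - \int_0^1 \frac{ \min \{ s, m_j \} }{s} \, ds = - o(1)
$$
outside discs whose radii have sum at most $5 m_j$. After discarding a set of $t$ of measure $o(1)$, we find that $u_j$ has the same sign as $H$ on the rest of the circle, and the lemma follows.
\hfill$\Box$
\vspace{.1in}

The next lemma is a standard passage to subharmonic limits, of the kind used in \cite{ES}. Write $I(t,u)$ for the mean of $u$ on $|z| = t$, and $u^- = \max \{ -u, 0 \}$.

\begin{lem}
\label{lempeaks}
Let $f$ be transcendental entire of finite lower order $\lambda$, and let $a_1, \ldots, a_q$ be distinct finite deficient values of $f$ with $\sum \delta(a_i,f) > 1 - \varepsilon$, where $0 < \varepsilon < 1$. Then there is a subharmonic function $u$ on $\C$ such that
\begin{equation}
\label{means}
I(t,u^+) \leq t^\lambda \quad \hbox{and} \quad 0 \leq I(t,u) \leq \varepsilon t^\lambda
\end{equation}
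for almost all $t > 0$. Furthermore, for almost all $t > 1$, we have $I(t,u^-) \geq 1 - \varepsilon$ and the circle $|z| = t$ meets at least $q$ components of $\{ u < 0 \}$.
\end{lem}
\textit{Proof.} Take P\'olya peaks $r_k \to \infty$ of order $\lambda$ \cite{DS}, so that, with $T_k = T(r_k,f)$,
$$
T(tr_k,f) \leq (t^\lambda + o(1)) T_k \quad \hbox{for each $t > 0$.}
$$
The lemma of the logarithmic derivative and the proof of the second fundamental theorem \cite[Chapter 2]{Hay} give
\begin{eqnarray*}
m(r, f'/(f-a_i)) &\leq& S(r), \qquad m(r,f') \, \leq \, T(r,f) + S(r), \\
m(r,1/f') &\geq& \sum_i m(r, 1/(f-a_i)) - S(r) \, \geq \, (1 - \varepsilon) T(r,f) - S(r)
\end{eqnarray*}
for large $r$. Here $S(r) = O( \log T(2r,f) + \log r)$, and so $S(tr_k) = o(T_k)$ for fixed $t$. Set
$$
u_k(z) = \frac{\log |f'(r_k z)|}{T_k}, \qquad v_{i,k}(z) = \frac{ \log |f(r_k z) - a_i|}{T_k} .
$$
These subharmonic functions are locally uniformly bounded above, and by Jensen's formula their means on any fixed circle $|z|=t$ are at least $-o(1)$. Hence, along a subsequence, they converge to subharmonic functions $u$ and $v_i$ in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Ho1}, and also in $L^1$ on almost every circle $|z| = t$. The estimates above give (\ref{means}). For almost all $t > 1$ they also give $I(t,u^-) \geq 1 - \varepsilon$, while $I(t,v_i^-) \geq \delta(a_i,f) > 0$ by the definition of deficiency. In addition, $u \leq v_i$ almost everywhere, and therefore everywhere.

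For such $t$ the circle $|z| = t$ contains points $z_i$ with $u(z_i) \leq v_i(z_i) < 0$. By Hartogs' lemma \cite[Theorem 4.1.9]{Ho1} we have $\limsup v_{i,k}(z_i) < 0$, so that $f(r_k z_i) \to a_i$. Suppose that $z_i$ and $z_l$ lie in the same component of the open set $\{ u < 0 \}$, and join them by a polygonal path in it. Hartogs' lemma supplies $\kappa > 0$ such that $u_k \leq - \kappa$ on this path for large $k$. Then
$$
f(r_k z_i) - f(r_k z_l) = O \left( r_k e^{- \kappa T_k} \right) \to 0 ,
$$
since $f$ is transcendental. This forces $i = l$.
\hfill$\Box$
\vspace{.1in}

Now suppose that Theorem \ref{thmEF} is false for some $\Lambda$. Then there are functions $f_j$, of lower orders $\lambda_j \leq \Lambda$ and with $\Delta(f_j) > 1 - 1/j$, for which its conclusion fails. We may assume that $\lambda_j \to \lambda$. For $j \geq 2$ choose $q_j$ finite deficient values of $f_j$ whose deficiencies have sum greater than $1 - 1/j$. If $f_j$ has only finitely many such values, take them all; otherwise take $q_j > \Lambda$. Let $u_j$ be given by Lemma \ref{lempeaks}.

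By (\ref{means}), a subsequence of $(u_j)$ converges in $L^1_{\rm loc}$ to a subharmonic function $H$ with $I(t,H) = 0$ and $I(t,H^+) \leq t^\lambda$ for almost all $t$. Since its means are constant, $H$ is harmonic, and $I(t,|H|) \leq 2 t^\lambda$ for all $t > 0$. Letting $t \to 0$ and $t \to \infty$ shows that $H$ has no non-zero Fourier coefficient, except possibly those of index $\pm \lambda$ when $\lambda$ is a positive integer. But $H \not\equiv 0$, because $I(t,H^-) \geq 1$ for $t > 1$. Hence $\lambda$ is a positive integer $p \leq \Lambda$, and $H = \re (cz^p)$ with $c \neq 0$.

For large $j$ in the subsequence, Lemmas \ref{lemcircles} and \ref{lempeaks} provide a circle which meets $\{ u_j < 0 \}$ in $p$ arcs and yet meets at least $q_j$ of its components. So $q_j \leq p \leq \Lambda$. By the choice of $q_j$, the function $f_j$ has at most $p$ finite deficient values. Since also $|\lambda_j - p| < 1/2$, this is a contradiction.
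\hfill$\Box$

\section{An example}\label{example}

Let $E$ be the set of all sums $\sum_{n \geq 1} 3 e_n 4^{-n}$ with $e_n \in \{ 0, 1 \}$. By a theorem of Garnett \cite{Ga} and Ivanov, the four-corner Cantor set $E + iE$ is removable for bounded analytic functions. The same is then true of the similar set
$$
K = \frac{1-2i}{3} \left( E + iE - \frac{1+i}2 \right) .
$$
Expansions in base $4$ show that $E + 2E = [0,3]$, and so
\begin{equation}
\label{proj}
\{ \re \zeta : \zeta \in K \} = [-1/2, 1/2] .
\end{equation}
At the $n$th stage of its construction, $K$ is covered by $4^n$ squares of side $\sigma = 4^{-n} \sqrt5 /3$, whose centres $\zeta_k$ are at least $3 \sigma$ apart. For $0 < \alpha < 3/2$ and $n \geq 2$, let $D_k(\alpha)$ be the closed disc of centre $\zeta_k$ and radius $\alpha \sigma$. These discs are disjoint, and their union $K_n(\alpha)$ lies in $B(0,1)$. Note that $K \subseteq K_n(3/4)$.

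The following lemma says that sources of small total strength can bring a flow to rest on a neighbourhood of $K$. It is a version for positive measures of the classical duality between bounded analytic functions and Cauchy transforms (see \cite{Gabook}). Cantor-type sets were used by Anderson and Eiderman \cite{AE} for the related purpose of making the logarithmic derivative of a polynomial large on a set with a large projection.

\begin{lem}
\label{lemdual}
Let $a$ be analytic on a neighbourhood of $|\zeta| \leq 2$ and let $\eta > 0$. If $n$ is large enough, there is a positive measure $\mu$ on $\partial K_n(1.4)$, with $\| \mu \| \leq \eta$, such that
$$
a(\zeta) + \int \frac{d\mu(\xi)}{\zeta - \xi} = 0 \quad \hbox{for all $\zeta \in K_n(1.3)$.}
$$
\end{lem}
\textit{Proof.} Let $M$ be the maximum of $|a|$ on $|\zeta| = 2$. Consider the functions $Q$ which are analytic outside $K_n(1.4)$ and satisfy $|Q| \leq 1$ and $Q(\infty) = 0$, and let $\omega_n$ be the supremum of $|Q(\xi)|$ over all such $Q$ and all $\xi$ with $|\xi| = 2$. By Montel's theorem and the removability of $K$, we have $\omega_n \to 0$.

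The Cauchy transforms $\int (\zeta - \xi)^{-1} d\mu(\xi)$ of the positive measures on $\partial K_n(1.4)$ of mass at most $\eta$ form a compact convex subset of $C(K_n(1.3))$. Suppose that $-a$ does not belong to it. The Hahn-Banach theorem then gives a complex measure $\nu$ on $K_n(1.3)$ such that
$$
\re \int q \, d\mu < - \re \int a \, d\nu, \qquad \hbox{where} \quad q(\xi) = \int \frac{d\nu(\zeta)}{\zeta - \xi} ,
$$
for all these $\mu$. Let $s$ be the maximum of $\re q$ on $\partial K_n(1.4)$. Since $q(\infty) = 0$, the maximum principle shows that $s \geq 0$ and that $\re q \leq s$ outside $K_n(1.4)$. Taking for $\mu$ a point mass, and using Cauchy's formula, we obtain
\begin{equation}
\label{sep}
\eta s < \left| \int a \, d\nu \right| = \left| \frac1{2 \pi i} \int_{|\xi| = 2} a(\xi) q(\xi) \, d\xi \right| \leq 2 M \max_{|\xi| = 2} |q(\xi)| .
\end{equation}
If $s = 0$ then $q$ vanishes outside $K_n(1.4)$, contrary to (\ref{sep}). Thus $s > 0$, and $Q = q/(2s - q)$ is one of the functions considered above. Since $q = 2sQ/(1+Q)$, it follows from (\ref{sep}) that $\eta < 4 M \omega_n /(1 - \omega_n)$, which is false for large $n$.
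\hfill$\Box$
\vspace{.1in}

Fix $\rho \in (0,1/2)$, and put $d = 1/20$ and $u_0(\zeta) = \exp( \rho d \, \re \zeta)$. Let $u_1$ be the subharmonic function which equals $u_0$ for $|\zeta| \geq 3$, is continuous, and is harmonic on $B(0,3)$. Let $\chi$ be a smooth function, equal to $1$ for $|\zeta| \leq 4$ and to $0$ for $|\zeta| \geq 9/2$. The Laplacian of $u_0$ has a positive lower bound on $4 \leq |\zeta| \leq 9/2$. Hence there exists $\eta > 0$ such that, for every positive measure $\mu$ on $B(0,1)$ with $\| \mu \| \leq \eta$, the Laplacian of $u_0 + \chi U^\mu$ is positive on this closed annulus.

Apply Lemma \ref{lemdual} with this $\eta$ and with $a = 2 \, \partial u_1 / \partial \zeta$, and keep the resulting $n$ and $\mu$ fixed. Then $u_1 + U^\mu$ has zero gradient on $K_n(1.3)$, and so is constant on each disc $D_k(1.3)$.

Let $W$ be the Green function of the complement of $K_n(1.3)$ with pole at infinity. Extend $W$ to each $D_k(1.3)$ by setting $W = \kappa ( |\zeta - \zeta_k|^2 - (1.3 \sigma)^2 )$. The normal derivative of the Green function has a positive lower bound on the boundary circles, so $W$ is subharmonic on $\C$ if $\kappa > 0$ is small. For all small $\tau \geq 0$ the function
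$$
U = u_1 + \chi \cdot ( U^\mu + \tau W)
$$
is therefore subharmonic, equals $u_0$ for $|\zeta| \geq 9/2$, and satisfies
\begin{equation}
\label{well}
U(\zeta) = c_k + \tau \kappa |\zeta - \zeta_k|^2 \quad \hbox{on $D_k(1.3)$,}
\end{equation}
with real constants $c_k$.

For $j \in \Z$ set
$$
\phi_j(\zeta) = \exp \left( jd + \frac{2 \pi i j}{11} + d \zeta \right), \qquad A_j = e^{j \rho d} .
$$
The $\phi_j$ are univalent on $B(0,5)$. The domains $\phi_j(B(0,5))$ are pairwise disjoint, because $11 d$ and $2 \pi /11$ both exceed $10 d$. Observe that $|\phi_j(\zeta)|^\rho = A_j u_0(\zeta)$, and define
\begin{equation}
\label{udef}
u(\phi_j(\zeta)) = A_j U(\zeta) \quad \hbox{for $|\zeta| < 5$ and $j \in \Z$,} \qquad u(z) = |z|^\rho \quad \hbox{elsewhere.}
\end{equation}
Then $u(z) \leq C |z|^\rho$ for some constant $C$, and $u$ is subharmonic on $\C$, the singularity at $0$ being removable. By (\ref{proj}),
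\begin{equation}
\label{meets}
\hbox{the circle $|z| = r$ meets $\phi_j(K)$ whenever $|\log r - jd| \leq d/2$.}
\end{equation}

Taking $\tau = 0$ gives the following result, which answers the question in \cite[Problem 1]{Er} affirmatively. The bound on the Riesz measure comes from Jensen's formula, since $u(0)=0$.

\begin{prop}
For each $\rho \in (0,1/2)$ there is a non-constant subharmonic function on $\C$ which vanishes at $0$, is at most $C|z|^\rho$, has Riesz mass at most $C' r^\rho$ in $|z| \leq r$ for every $r > 0$, and is locally constant on an open set meeting every circle $|z| = r > 0$.
\end{prop}

\section{Proof of Theorem \ref{thmF}}\label{pfF}

Let $u$ be given by (\ref{udef}), this time with $\tau > 0$. Denote by $C$ positive constants independent of $j$ and $r$, not necessarily the same at each occurrence. Put $b_k = c_k + \tau \kappa \sigma^2$. By (\ref{well}) there exists $\beta > 0$ such that
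\begin{equation}
\label{gap}
U \leq b_k - \beta \quad \hbox{on $D_k(0.9)$,} \qquad U \geq b_k + \beta \quad \hbox{on $D_k(1.3) \setminus D_k(1.1)$.}
\end{equation}
Choose smooth functions $\chi_k$, with $0 \leq \chi_k \leq 1$, equal to $1$ near $D_k(1.1)$ and supported in $D_k(1.2)$. Define a smooth function $h$ on $\C$ by
$$
h(\phi_j(\zeta)) = (-1)^j \sum_k \exp (A_j b_k) \, \chi_k(\zeta) \quad \hbox{for $|\zeta| < 5$ and $j \geq 0$,}
$$
with $h = 0$ elsewhere. Let $dS$ denote area measure. The integral of $|\bar\partial h|^2 \, dS$ is conformally invariant, and so (\ref{gap}) gives
$$
\int_\C |\bar\partial h|^2 e^{-2u} \, dS \leq C \sum_{j \geq 0} \exp(-2 \beta A_j) < \infty .
$$
Since $u$ is subharmonic, H\"ormander's theorem \cite[Theorem 4.4.2]{Ho2} provides $v$ with
\begin{equation}
\label{horm}
\bar\partial v = \bar\partial h, \qquad \int_\C |v|^2 e^{-2u} (1 + |z|^2)^{-2} \, dS < \infty .
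\end{equation}
Thus $f = h - v$ is entire. Because $u \leq C|z|^\rho$ and $|h| \leq \exp(C |z|^\rho)$, the function $|f|^2 \exp(-C|z|^\rho)$ is integrable for large $C$. The mean value inequality then yields $\log M(r,f) = O(r^\rho)$.

On $\phi_j(D_k(0.9))$, for $j \geq 0$, the function $h$ is constant and $v$ is analytic. By (\ref{gap}), (\ref{horm}) and Cauchy's estimates,
$$
|v| + |v'| \leq C e^{2jd} \exp ( A_j (b_k - \beta)) \quad \hbox{on $\phi_j(D_k(0.8))$.}
$$
Hence, as $j \to + \infty$, we have uniformly on $\phi_j(D_k(0.8))$
\begin{equation}
\label{small}
f = (-1)^j \exp(A_j b_k) (1 + o(1)), \qquad \left| \frac{f'}{f} \right| \leq \exp \left( - \frac{\beta A_j}2 \right) .
\end{equation}
The alternating signs show that $f$ is not constant.

Let $r$ be large, and choose $j$ with $|\log r - jd| \leq d/2$. By (\ref{meets}) and the inclusion $K \subseteq K_n(3/4)$, the circle $|z| = r$ contains an arc of angular measure at least $d \sigma /20$ lying in some $\phi_j(D_k(0.8))$. Since $A_j \geq e^{-\rho d/2} r^\rho$, it follows from (\ref{small}) that there exists $c > 0$ with
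$$
m(r, f/f') \geq c r^\rho \quad \hbox{for all large $r$.}
$$
On the other hand, the first fundamental theorem and the lemma of the logarithmic derivative give
$$
m(r,f/f') \leq T(r,f'/f) + O(1) \leq T(r,f) + O(\log r) \leq C r^\rho .
$$
Therefore $f$ has order exactly $\rho$, and
$$
\delta(0,f'/f) = \liminf_{r \to \infty} \frac{m(r,f/f')}{T(r,f'/f)} > 0 .
$$
\hfill$\Box$

\end{document}
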